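\documentclass[11pt]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Hb}{\overline H}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hess}{\operatorname{Hess}}

\title[Extension theorems for arbitrary algebraic surfaces]{Extension theorems for arbitrary algebraic surfaces in three dimensional vector spaces over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to one endpoint, the $L^2-L^r$ extension exponents of every algebraic surface in $\F_p^3$ with about $p^2$ points, where $p$ is prime. If the surface contains no line, the estimate holds for all $r>3$, and it holds in weak type at $r=3$. If it contains a line but no plane, the exact range is $r\ge4$. No smoothness, curvature or homogeneity is assumed. This is the three dimensional counterpart of a theorem of Koh and Shen on plane curves. Apart from the endpoint, it contains the Mockenhaupt--Tao conjecture for the paraboloid over prime fields, where the known range was $r>10/3$. The proof treats the Fourier matrix as an intersection matrix of algebraic cycles and bounds it by a Hodge--Riemann inequality in characteristic $p$, which we also prove.
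\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Stein's extension problem asks how integrable the Fourier transform of a density on a hypersurface must be. In Euclidean space the answer depends on curvature. The circle was understood long ago (\cite{Zy74}), while a proof of the conjectured range $r>3$ for the sphere in $\mathbb R^3$ was announced only recently (\cite{OA1}).

Mockenhaupt and Tao (\cite{MT04}) posed the problem for algebraic varieties over finite fields and solved it for the parabola, and Iosevich and Koh (\cite{IK08}) treated the other conics. Koh and Shen (\cite{KS12}) then showed that curvature plays no part in two dimensions: a curve in $\F_q^2$ with about $q$ points has the optimal $L^2-L^4$ estimate exactly when it contains no line. It is natural to ask whether lines remain the only obstruction for surfaces in three dimensions, where the optimal estimate would be $L^2-L^3$.

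This has been open even for the paraboloid $\xi_3=\xi_1^2+\xi_2^2$ with $-1$ a non-square, for which it was conjectured in \cite{MT04}. Over prime fields the range $r>18/5$ of \cite{MT04} was improved several times, in particular to $r\geq 32/9$ by Rudnev and Shkredov (\cite{RS18}) and to $r>176/51$ by Lewko (\cite{Le26a}). The best known range is $r>10/3$, due to Lewko (\cite{Le26b}) and to Miao and Xie (\cite{MX26}). These arguments rely on the explicit Fourier transform of the paraboloid. For other surfaces we know of no $L^2-L^r$ estimate with $r<4$. The exponent $r=4$ was obtained for spheres in \cite{IK08} and for homogeneous surfaces in \cite{KS10}, and Pham and Xue (\cite{PX26}) recently proved the sharp $L^{8/5}-L^4$ estimate for spheres without lines.

Our main theorem answers the question for all surfaces over prime fields, up to the endpoint. The notation is recalled in Section \ref{sec2}.

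\begin{theorem}\label{Main}
Let $p$ be a prime, let $P\in\F_p[\xi_1,\xi_2,\xi_3]$ be non-zero, and suppose that $V=\{\xi\in\F_p^3:P(\xi)=0\}$ satisfies $|V|\sim p^2$.
\begin{enumerate}
\item[(i)] If $V$ contains no line, then for all $f$ and all $\lambda>0$,
\begin{equation}\label{weak}
|\{x\in\F_p^3:|(fd\sigma)^\vee(x)|>\lambda\}|\lesssim\lambda^{-3}\|f\|_{L^2(V,d\sigma)}^3.
\end{equation}
Consequently $R^*(2\to r)\lesssim1$ for every $r>3$. This fails for $r<3$.
\item[(ii)] If $V$ contains a line but no plane, then $R^*(2\to r)\lesssim1$ if and only if $r\ge4$.
\item[(iii)] If $V$ contains a plane, then $R^*(2\to r)\lesssim1$ only for $r=\infty$.
\end{enumerate}
\end{theorem}

Lines and planes here are those of $\F_p^3$; the surface may well contain lines over an extension field. Implied constants depend only on $\deg P$, on the exponents, and on a lower bound for $|V|/p^2$. The words ``bounded'' and ``large'' refer to $\deg P$.

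\begin{remark}
The content of the theorem is \eqref{weak}. Marcinkiewicz interpolation with the trivial $L^1-L^\infty$ bound gives $R^*(s\to r)\lesssim1$ whenever $r>3$ and $r\ge 3s'/2$. This is the whole range allowed by the necessary conditions \eqref{nec}, except for $r=3$. There we obtain only $R^*(2\to3)\lesssim(\log p)^{1/3}$. We do not treat fields of non-prime order.
\end{remark}

Lewko (\cite{Le26a}) observed that endpoint estimates over $\F_p$ transfer to integer points. The weak type bound is enough for the following application.

\begin{theorem}\label{integer}
Let $P\in\mathbb Z[\xi_1,\xi_2,\xi_3]$, and suppose that for infinitely many primes $p$ its zero set in $\F_p^3$ contains no line. Then for $2\le r<3$ and all finitely supported $(c_\xi)$,
$$\Big\|\sum_{\xi\in\mathbb Z^3:\,P(\xi)=0}c_\xi e^{2\pi i x\cdot\xi}\Big\|_{L^r(\mathbb T^3)}\le C(r,\deg P)\Big(\sum|c_\xi|^2\Big)^{1/2}.$$
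\end{theorem}

This applies to every surface without complex lines, to the elliptic paraboloid, and uniformly to the spheres $|\xi|^2=R>0$.

\begin{remark}
To prove \eqref{weak} we cover a set $A\subset\F_p^3$ by surfaces $X$ of total degree about $|A|^{1/3}$, following the polynomial method of Dvir (\cite{Dv09}) and Guth and Katz (\cite{GK10}). We then show that the Fourier matrix between $X$ and $V$ has squared norm $O(p^2\deg X)$. The linear dependence on $\deg X$ is the main point. It comes from viewing that matrix as an intersection matrix, as in Weil's proof of the Riemann hypothesis for curves (\cite{We48}). Related cycles attached to rational points were studied by Shimada (\cite{Sh12}).

In place of the Hodge index theorem we need Theorem \ref{HR}. For smooth varieties it is the semidefinite part of Grothendieck's standard conjecture of Hodge type (\cite{Gr69}); see \cite{An21,OA2} for abelian varieties. We prove it in Section \ref{sec3} from the hard Lefschetz theorem. The use of high tensor powers goes back to Deligne (\cite{De80}), and hypersurfaces with nodes along a given cycle were used by Thomas (\cite{Th05}). Section \ref{sec4} contains the estimates for pairs of surfaces, and Sections \ref{sec5} and \ref{sec6} complete the proofs.
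\end{remark}

\section{Notation and elementary extension estimates}\label{sec2}

Fix a non-trivial additive character $\chi$ of $\F_p$. We give $V$ the uniform probability measure $d\sigma$ and put
$$(fd\sigma)^\vee(x)=\frac1{|V|}\sum_{\xi\in V}\chi(x\cdot\xi)f(\xi).$$
Then $R^*(s\to r)$ is the norm of this operator from $L^s(V,d\sigma)$ to $L^r(\F_p^3)$ with counting measure. For $A,B\subset\F_p^d$, let $M(A,B)$ be the squared operator norm of the matrix $(\chi(a\cdot b))$, that is, the least constant with
$$\sum_{a\in A}\Big|\sum_{b\in B}\chi(a\cdot b)f(b)\Big|^2\le M(A,B)\sum_{b\in B}|f(b)|^2.$$
It is symmetric, it is monotone and subadditive in each argument, and $M(A,B)\le p^d$ by Plancherel's theorem.

We may assume that $p$ is large. Geometry takes place over $k=\overline{\F}_p$, and ``rational'' means defined over $\F_p$. For a vector $\xi$ we write $\xi^p$ for its coordinatewise power. For a surface $Y\subset\A^3$, let $Y_\infty\subset\PP^2$ be its curve at infinity. The \emph{normal} at a smooth point of a surface is the direction of the gradient of its equation.

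\subsection{Necessary conditions}
For $|V|\sim p^2$, the estimate $R^*(s\to r)\lesssim1$ requires
\begin{equation}\label{nec}
r\ge3\quad\text{and}\quad r\ge 3s'/2;
\end{equation}
see \cite{MT04}. If $V$ contains an affine subspace of dimension $j$, testing with its indicator gives $R^*(2\to r)\gtrsim p^{(j-2)/2+(3-j)/r}$. So a line forces $r\ge4$ and a plane forces $r=\infty$. This proves the negative assertions of Theorem \ref{Main}.

\subsection{Fourth moment estimates}
The argument here is essentially that of \cite{KS12}. Suppose that $B\subset\F_p^d$ satisfies $|B\cap(B+h)|\le K$ for all but $K$ values of $h$. Orthogonality and the Cauchy--Schwarz inequality give
\begin{equation}\label{four}
\sum_x\Big|\sum_{b\in B}\chi(x\cdot b)f(b)\Big|^4=p^d\sum_h\Big|\sum_bf(b)\overline{f(b-h)}\Big|^2\le2Kp^d\Big(\sum|f|^2\Big)^2.
\end{equation}
A variety of degree less than $p$ which is invariant under translation by $h$ is invariant under the whole line $kh$. Hence, by B\'ezout's theorem, we may take $K\lesssim p$ for the rational points of an irreducible surface of bounded degree other than a rational plane. Applying this to each component of $V$ completes the proof of Theorem \ref{Main}(ii).

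\begin{lemma}\label{easy}
Suppose that $V$ contains no line.
\begin{enumerate}
\item[(a)] If $B\subset V$ lies on a curve of bounded degree, then $M(A,B)\lesssim p^2|A|^{1/3}$ for all $A\subset\F_p^3$.
\item[(b)] If $A$ is a union of $L$ parallel lines, then $M(A,V)\lesssim p^2L^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every line meets $V$ in $O(1)$ points, and an irreducible curve other than a line is not invariant under a non-zero translation. So \eqref{four} holds with $K\lesssim1$ on each component of the curve. By Cauchy--Schwarz, $M(A,B)\lesssim p^{3/2}|A|^{1/2}\le p^2|A|^{1/3}$. For (b), change coordinates so that $A=A'\times\F_p$. Plancherel's theorem in $x_3$ gives $M(A,V)\le p\max_tM(A',V_t)$, where $V_t\subset\F_p^2$ is the slice $\xi_3=t$. The same argument with $d=2$ gives $M(A',V_t)\lesssim pL^{1/2}$.
\end{proof}

\section{A Hodge--Riemann inequality in characteristic $p$}\label{sec3}

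In this section $p$ is any odd prime. Schemes are quasi-projective over $k$, varieties are integral, and ``general'' refers to the closed points of a dense open set. Cohomology has coefficients in $\overline{\Q}_\ell$, and Tate twists are omitted. The group $H^j_c(T)$ has weights at most $j$. We write $\Hb^j_c(T)$ for its quotient of weight $j$, and $\Hb^j(T)$ when $T$ is projective. In that case $\Hb^*(T)$ is a ring. We identify Cartier divisors with their classes, and put $K(T)=K_0(T)\otimes\Q$.

\begin{theorem}\label{HR}
Let $S$ be a projective variety of dimension $2n\ge2$, possibly singular, and let $H$ be an ample divisor. Let $\alpha\in K(S)$ and $c=\ch_n(\alpha)$. If $Hc=0$ in $\Hb^{2n+2}(S)$, then $(-1)^n\int_Sc^2\ge0$.
\end{theorem}

\subsection{Key facts for the proof of Theorem \ref{HR}}
We use the following standard consequences of \cite{De80,BBD}.

\smallskip
\noindent(W1) If $Z\subset T$ is closed, then $\Hb^j_c(T\setminus Z)\to\Hb^j_c(T)\to\Hb^j_c(Z)$ is exact. Pull-back by a proper surjective morphism is injective on $\Hb^j_c$.

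\smallskip
\noindent(W2) If $T$ is projective of pure dimension $N+1$, then multiplication by an ample $\Q$-divisor is injective on $\Hb^N(T)$. Indeed, $\Hb^*(T)$ embeds in intersection cohomology (\cite[Theorem 2.1]{BE09}), where the hard Lefschetz theorem holds.

\smallskip
\noindent(W3) Let $\pi:\mathcal T\to\mathcal B$ be a morphism to a smooth variety of dimension $e$. Over a dense open set the groups $\Hb^j_c(\mathcal T_b)$ form a pure, and hence semisimple, local system. Let $C^j(\mathcal T/\mathcal B)$ be its space of monodromy coinvariants. A class on any closed fiber extends to an \'etale neighborhood and so has an image in $C^j(\mathcal T/\mathcal B)$. There is an injection
$$C^j(\mathcal T/\mathcal B)\hookrightarrow\Hb_c^{j+2e}(\mathcal T),$$
which sends this image to the Gysin image of the class. Indeed, $C^j$ is the top weight part of $H^{2e}_c(\mathcal B,R^j\pi_!\overline{\Q}_\ell)$, and the Leray differentials into this term come from lower weights. By semisimplicity, a monodromy invariant class on the general fiber vanishes if its Gysin image does.

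\smallskip
The next lemma says that, under suitable conditions, a part of a fiber cannot carry more self-intersection than the whole fiber.

\begin{lemma}\label{component}
Let $Q$ be a projective variety of dimension $2n+1$, and let $t:Q\to\PP^1$ be a non-constant morphism whose fiber $F=t^{-1}(0)$ is a sum $G+G'$ of effective Cartier divisors. Let $z\in\Hb^{2n}(Q)$ satisfy $\int z^2F\ne0$ and $z|_{G\cap G'}=0$. Suppose that
$$zG=\gamma\,zF\quad\text{and}\quad zL=\lambda\,zF$$
for some ample $L$ and some $\gamma,\lambda\in\Q$. Then $\gamma\le1$.
\end{lemma}

\begin{proof}
After multiplying $L$ by an integer and adding a multiple of $F$, we may assume that $\lambda>0$ and that $L$ and $L-G$ are globally generated. Suppose that $\gamma>1$, and choose $m$ with $\gamma^m>m\lambda$. For $a\in\A^m$ let
$$T_a=\{(q_1,\dots,q_m,s)\in Q^m\times\PP^1:\ 1/t(q_i)=1/s+a_i\text{ for all }i\}.$$
This is flat over $\PP^1$, of pure dimension $2nm+1$, and its fiber $F_0=\{s=0\}$ is the product of $m$ copies of $F$. Let $\widetilde T_a$ be the blow-up of $T_a$ along $G\times\dots\times G$, with exceptional divisor $E$. Write $z_i,L_i$ for the pull-backs from the $i$-th factor, and put $\zeta=z_1\cdots z_m$. Then $L_i\zeta=\lambda F_0\zeta$. We claim that for general $a$,
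\begin{equation}\label{claim}
E\zeta=\gamma^mF_0\zeta.
\end{equation}

Grant this. The divisor $\sum L_i-E$ is globally generated, so $\sum L_i-\theta E$ is ample for $0<\theta<1$. For $\theta=m\lambda/\gamma^m$ it annihilates $\zeta$. Thus $\zeta=0$ by (W2), although $\int\zeta^2F_0=(\int z^2F)^m\ne0$. This is a contradiction.

It remains to prove \eqref{claim}. By (W1) there is a class $y$ on $F$, compactly supported on $F\setminus G'$, which agrees with $z$ on $G$. Its Gysin image in $Q$ is $zG=\gamma zF$. By (W3), $y$ and $\gamma z|_F$ have the same image in $C^{2n}(Q/\PP^1)$.

On $\widetilde T_a$ we have $F_0=E+E'$, where $E'$ is effective and lies over the locus on which some $q_i$ belongs to $G'$. The class $y^{\otimes m}$ vanishes on $E'$ and equals $\zeta$ on $E$. Hence $E\zeta-\gamma^mF_0\zeta$ is the pull-back of the Gysin image in $T_a$ of
$$\omega=y^{\otimes m}-(\gamma z|_F)^{\otimes m}\in\Hb^{2nm}(F_0).$$
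As $a$ varies, these Gysin images form a monodromy invariant class. Let $\mathcal T$ be the total space of the $T_a$. By (W3) and the transitivity of Gysin maps, it suffices to show that $\omega$ has image zero in $C^{2nm}(\mathcal T/\PP^1\times\A^m)$. This family is the pull-back of $Q^m\to(\PP^1)^m$ by a map which, where $s\ne0$, is a trivial $\A^1$-bundle over $(\PP^1\setminus0)^m$. Its monodromy group is therefore the product of those of the factors. So the image of $\omega$ can be computed in $C^{2n}(Q/\PP^1)^{\otimes m}$, where it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{HR}}
\emph{Step 1: an irreducible cycle.} Replacing $\alpha$ by a multiple of its Adams component of weight $n$, we may assume that $\ch(\alpha)=c$ and $\alpha=[\mathcal E]-r[\OO(lH)]$, with $\mathcal E$ a vector bundle of rank $r\ge n$. Then $c_n(\mathcal E(l'H))$ is $\pm(n-1)!\,c$ plus a multiple of $H^n$. Take $l'$ large, and let $Z$ be the degeneracy locus of $r-n+1$ general sections of $\mathcal E(l'H)$, as in Kleiman's work \cite{Kl69}. The rank never drops by two, since this is a condition of codimension $2n+2$. By the usual Bertini arguments, $Z$ is irreducible, regularly embedded of codimension $n$, not contained in the singular locus of $S$, and smooth outside it. After rescaling $c$,
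$$[Z]=c+\nu H^n\quad\text{with }\nu\in\Q.$$

Let $\kappa$ be a large integer, let $d$ be a general section of $\OO(\kappa H)$, and put $D=\{d=0\}$. The universal divisor is a vector bundle over $S$, and the Gysin image of $c|_D$ in it corresponds to $\kappa Hc=0$. Therefore $c|_D=0$ in $\Hb^{2n}(D)$, by (W3).

\emph{Step 2: a degenerating double cover.} Let $R$ be the blow-up of $S\times\PP^1$ along $D\times\{0\}$, and let $\epsilon$ be the equation of the exceptional divisor. With $t=t_1/t_0$ the coordinate on $\PP^1$, put $\delta=t_0d/\epsilon$ and $\tau=t_1/\epsilon$. These sections have no common zero, and $\{\tau=0\}$ is a copy of $S$ with normal bundle $\OO(-\kappa H)$. For $h$ in the vector space $\mathcal B=H^0(S,I_Z(2\kappa H))$, consider the double cover of $R$
$$Q_h:\quad w^2=\delta^2+\tau^2h.$$
Its fiber over $t=0$ is $F=G+G'$, where $G=\{\epsilon=0\}$, and $G'=\{\tau=0\}$ consists of two disjoint copies $S^\pm$ of $S$, on which $w=\pm\delta$. The preimage of $Z$ has two irreducible components $Z^\pm$, on which again $w=\pm\delta$.

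Take $h$ general. Locally $Z=\{f_1=\dots=f_n=0\}$ and $h=\sum f_ih_i$, so the equation of $Q_h$ reads $(w-\delta)(w+\delta)=\tau^2\sum f_ih_i$. Thus $Z^\pm$ is regularly embedded in $Q_h$ except where $\delta$ and all the $h_i$ vanish. The $h_i$ define a general section of the twisted conormal bundle of $Z$. It has finitely many zeros, all transversal, outside $D$ and the singular locus of $S$. The exceptional points therefore lie over $t_0=0$, and they are ordinary double points of $Q_h$. Let $Q$ be the blow-up of these points. Its exceptional divisor $E$ is a disjoint union of smooth quadrics of dimension $2n$. The strict transforms of $Z^\pm$ are regularly embedded, and we set
$$z=[Z^+]-[Z^-]+\frac\nu\kappa H^{n-1}(S^+-S^-)\in\Hb^{2n}(Q).$$
Then $z|_{S^\pm}=\pm c$. In particular $z$ vanishes on $G\cap G'$, which consists of two copies of $D$.

\emph{Step 3: signs.} On a general fiber of $t$, the sum $[Z^+]+[Z^-]$ is the pull-back of $[Z]$, and the normal bundle $N^+$ of $Z^+\cong Z$ has total Chern class $c(N_{Z/S})(1+\kappa H)/(1+2\kappa H)$. Therefore
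$$\int z^2F=4\int_Zc_n(N^+)-2\int_S[Z]^2=(-1)^n2^{n+1}\kappa^n\deg Z+O(\kappa^{n-1}).$$
For large $\kappa$ this has sign $(-1)^n$. Also $\int z^2G=\int z^2F-2\int_Sc^2$. So the theorem follows if
\begin{equation}\label{ratio}
\int z^2G\Big/\int z^2F\le1.
\end{equation}

\emph{Step 4: proportionality.} Some rational combination of $H,F,G,E$ is ample on $Q$. Hence \eqref{ratio} follows from Lemma \ref{component} once we know that $zH$, $zG$ and $zE$ are multiples of $zF$. The multipliers are then rational, being ratios of intersection numbers.

Let the superscript $-$ denote the anti-invariant part for $w\mapsto-w$. This involution acts on each quadric by a reflection, so $H^j(E)^-=0$ for $j\ne2n$, and $\Hb^{2n+2}(Q)^-=\Hb^{2n+2}(Q_h)^-$. The classes $zH,zF,zG,zE$ lie in this space, and they vanish on $G'$ because $Hc=0$. By (W1) they lie in a quotient of $\Hb_c^{2n+2}(Q_h\setminus G')^-$. They are monodromy invariant as $h$ varies. Let $\mathcal Q$ be the total space of the $Q_h\setminus G'$, and let $e=\dim\mathcal B$. By (W3), it suffices to show that
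$$\dim H_c^{2n+2+2e}(\mathcal Q)^-\le1.$$
Project $\mathcal Q$ to $R\setminus\{\tau=0\}$. Over a point not lying above $Z$, the pairs $(w,h)$ form an affine space, which has no anti-invariant cohomology. The rest of $\mathcal Q$ is $((Z^+\cup Z^-)\setminus G')\times\mathcal B$. It has two irreducible components of dimension $n+1+e$, and the involution exchanges them. So its anti-invariant cohomology in the top degree $2n+2+2e$ is one dimensional. \qed

\section{Key estimates for pairs of surfaces}\label{sec4}

\subsection{The Fourier matrix as an intersection matrix}
In characteristic $p$, algebraic $K$-theory agrees rationally with homotopy $K$-theory (\cite{We89}), and the latter satisfies cdh descent (\cite{Ci13}). We need two consequences.

\smallskip
\noindent(K1) $K(T\times\A^1)=K(T)$.

\smallskip
\noindent(K2) Let $\pi:S'\to S$ be projective and an isomorphism over $S\setminus\Delta$, with $\Delta$ closed. If $\alpha'\in K(S')$ vanishes on the reduced scheme $\pi^{-1}(\Delta)$, then $\alpha'=\pi^*\alpha$ for some $\alpha\in K(S)$ which vanishes on $\Delta$.

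\smallskip
Let $X,Y$ be normal affine varieties of dimension $n$ with maps $x:X\to\A^3$ and $\xi:Y\to\A^3$. Let $A\subset X$ and $B\subset Y$ be finite sets of smooth points, which these maps identify with subsets of $\F_p^3$. Let $W$ be a regular function on $X\times Y$ such that the \'etale cover
$$U:\quad w^p-w=W$$
of $X\times Y$ is irreducible. A \emph{splitting at $A$} consists of a smooth open neighborhood $N$ of $A$, generators $f_1,\dots,f_n$ of the ideal of $A$ in $N$, and an identity
\begin{equation}\label{split}
W=\sum_{i=1}^nf_ig_i+\phi^p-\phi\quad\text{on }N\times Y,\qquad\phi=x\cdot\xi.
\end{equation}
Its \emph{degree} $e_A$ is the degree of $(\mathrm{pr}_N,g):N\times Y\to N\times\A^n$, taken to be $0$ if the map is not dominant. A \emph{splitting at $B$} and its degree $e_B$ are defined symmetrically, but with $\phi=0$.

Given a splitting at $A$, the functions $g$ and $w-\phi$ map the part of $U$ above $N$ to the hypersurface
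$$\mathcal N=\{g_0(w^p-w)=f_1g_1+\dots+f_ng_n\}\subset N\times\PP^n\times\PP^1.$$
For $a\in A$ and $j\in\F_p$, the variety $\mathcal N$ contains $\{a\}\times\PP^n\times\{j\}$ and is smooth along it. The normal bundle is $\ker(\OO^{n+1}\to\OO(1))$, whose top Chern number is $(-1)^n$.

A \emph{model} is a projective variety $S$, birational to $U$, on which the maps to $\PP^n\times\PP^1$ and to a compactification of $N$ are morphisms. The part of $S$ above $N$ is proper over $\mathcal N$. Take the derived pull-back of the structure sheaf of $\{a\}\times\PP^n\times\{j\}$ and extend it by zero. This is a perfect complex, and it defines a class $\alpha_{a,j}\in K(S)$. These classes are compatible with pull-back between models. A splitting at $B$ gives classes $\alpha_{b,j}$ in the same way. By a \emph{difference} we mean a class $\alpha_{a,j}-\alpha_{a,j'}$ or $\alpha_{b,j}-\alpha_{b,j'}$.

\begin{lemma}\label{gram}
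\begin{enumerate}
\item[(a)] Let $\Delta$ be a reduced closed subscheme of a model, whose part above some neighborhood of $a$ maps into $\{g_0=0\}$. Then the differences at $a$ vanish in $K(\Delta)$. The same holds at $b$.
\item[(b)] Let $S$ be a projective variety birational to $U$, with an ample divisor $H$. Suppose that every difference is, on a suitable model, the pull-back of some $\alpha\in K(S)$ with $H\ch_n(\alpha)=0$ in $\Hb^*(S)$. Then $M(A,B)\le e_Ae_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Where $w\ne\infty$, the divisor $\{g_0=0\}$ of $\mathcal N$ is the product of $\A^1$ with $\{\sum f_ig_i=0\}\subset N\times\PP^{n-1}$, which is smooth above $a$. So the structure sheaves of $\{a\}\times\PP^{n-1}\times\{j\}$, for $j\in\A^1$, form a family of perfect complexes on this divisor. Pull the family back to $\Delta$, extend by zero and apply (K1). This proves (a).

For (b), put $z_{a,j}=\ch_n(\alpha_{a,j})$ and $z_{b,j}=\ch_n(\alpha_{b,j})$. Their intersection numbers do not depend on the model, so we use one which contains $U$. By the projection formula, $\int z_{a,j}^2=(-1)^ne_A$ and $\int z_{b,j}^2=(-1)^ne_B$. Distinct classes of the same kind have disjoint supports. The supports of $z_{a,j}$ and $z_{b,j'}$ can meet only above the point $(a,b)$. There they are the smooth subvarieties $\{a\}\times Y$ and $X\times\{b\}$, lifted to $U$ by $w=a\cdot\xi+j$ and $w=j'$. Hence $\int z_{a,j}z_{b,j'}$ is $1$ if $j'=a\cdot b+j$ and $0$ otherwise.

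Let $\mu,\nu$ be rational valued, with $\sum_j\mu(a,j)=\sum_j\nu(b,j)=0$ for all $a,b$. Theorem \ref{HR}, applied to $\sum\mu\,\alpha_{a,j}\pm\sum\nu\,\alpha_{b,j}$, gives
$$2\Big|\sum_{a,b,j}\mu(a,j)\,\nu(b,a\cdot b+j)\Big|\le e_A\|\mu\|_2^2+e_B\|\nu\|_2^2.$$
So this bilinear form has norm at most $(e_Ae_B)^{1/2}$, and the same is true of its complexification. Now take $\mu(a,j)=\mu_0(a)\chi(-j)$ and $\nu(b,j)=\nu_0(b)\chi(j)$.
\end{proof}

Now let $X,Y\subset\A^3$ be irreducible surfaces, and let $A,B$ be sets of smooth rational points on them. When forming $U$ we pass to the normalizations without changing notation. Put
$$\eta=\xi^p-\xi,\qquad W_0=x\cdot\eta=(x-x^p)\cdot\xi^p+(x\cdot\xi)^p-x\cdot\xi.$$
Near $A$, write $x-x^p=f_1\theta_1+f_2\theta_2$, where $f_1,f_2$ generate the ideal of $A$ and the $\theta_i$ are vector valued. Differentiating shows that $\theta_1(a),\theta_2(a)$ span the tangent plane of $X$ at $a$. Do the same with $\eta$ near $B$. We obtain splittings of $W_0$ with
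\begin{equation}\label{std}
g_i=\theta_i(x)\cdot\xi^p,\quad e_A\le p^2\deg Y;\qquad\qquad g_i=\theta_i(\xi)\cdot x,\quad e_B\le\deg X.
\end{equation}
What remains is to find the ample divisor required in Lemma \ref{gram}(b). We do this in two different ways.

\subsection{Normals outside $Y_\infty$}

\begin{proposition}\label{propA}
Let $X,Y\subset\A^3$ be irreducible surfaces of any degrees, with $Y$ rational. Let $A\subset X$ and $B\subset Y$ be sets of smooth rational points. If the normal of $X$ at each point of $A$ lies outside $Y_\infty$, then
$$M(A,B)\le7^3p^2\deg X\deg Y.$$
\end{proposition}

\begin{proof}
We add one variable on each side, so that all the differences become compactly supported on a single affine variety. Let $X'=X\times\A^1_\tau$ and $Y'=Y\times\A^1_u$, and regard $A$ and $B$ as subsets of $\{\tau=0\}$ and $\{u=0\}$.

Let $I$ be the ideal of $B$ in $\OO(Y)$, and choose $f_1,f_2\in I$ generating $I/I^2$. The ideal $I/(f_1,f_2)$ equals its square, so it is generated by an idempotent, which we lift to $e\in I^2$. Then $f_1$, $f_2$ and $f_3=e+(1-e)u$ generate the ideal of $B$ on all of $Y'$; this device is taken from \cite{MK78}. Choose linear forms $l_1,l_2$ with no common zero on $X_\infty$, and put
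$$W=W_0+\tau u+\tau^2h,\qquad h=l_1(x)f_1+l_2(x)f_2+e.$$
Let $U$ be the corresponding cover of $X'\times Y'$. It is irreducible because of the term $\tau u$.

\emph{The splitting at $A$.} To \eqref{std} add the term $\tau g_3$, where $g_3=u+\tau h$. At $a\in A$ the forms $g_1,g_2$ vanish only when $\xi^p$ is normal to $X$. Since $Y_\infty$ is stable under Frobenius, they have no common zero on $Y_\infty$. After shrinking $N$, the map $(\mathrm{pr}_N,g)$ is therefore finite, and $e_A\le p^2\deg Y$.

\emph{The splitting at $B$.} As $\eta$ and $h$ vanish on $B$, we can write $W=f\cdot g$ on all of $X'\times Y'$, with $f=(f_1,f_2,f_3)$ and with $g$ of degree at most $3$ in $(x,\tau)$. Add to $g$ the cross product $\omega\times f$, where $\omega$ is a general triple of polynomials of degree at most $7$ in $(x,\tau)$. This gives a splitting with $e_B\le7^3\deg X$. Let
$$\rho=(\mathrm{pr}_{Y'},g):X'\times Y'\to Y'\times\A^3,$$
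and let $\Gamma$ be the closed set where $\rho$ is not quasi-finite. We claim that
\begin{equation}\label{small}
\Gamma\subset X'\times B\quad\text{and}\quad\dim\Gamma\le2.
\end{equation}
Fix $(x',y')\in X'\times Y'$ with $y'\notin B$. Then $f(y')\ne0$, and $W(\cdot,y')$ is non-constant because $u,f_1,f_2,e$ do not all vanish at $y'$. The fiber of $\rho$ through $(x',y')$ is cut out of a level surface of $W(\cdot,y')$ by two components of $g$. As $\omega$ varies, these run through all pairs of polynomials of degree at most $7$. Such a polynomial is constant on a given variety of positive dimension only under at least $7$ linear conditions. So the $\omega$ for which $(x',y')\in\Gamma$ form a set of codimension at least $7$. Since $\dim(X'\times Y')=6$, the first part of \eqref{small} follows. On $X'\times\{b\}$ we have
$$g=(l_1'(x)+\tau^2l_1(x),\ l_2'(x)+\tau^2l_2(x),\ \tau)$$
with $l'_1,l'_2$ linear. This map is finite for general $\tau$, which proves the second part.

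\emph{The affine variety.} Write $\Gamma$ also for its preimage in $U$. Let $U^+$ be the normalization of $Y'\times\A^3$ in the function field of $U$. It is affine, $U$ maps to it, and $U\setminus\Gamma\to U^+$ is an open immersion by Zariski's main theorem. Let $S$ be a projective closure of $U^+$, with $H$ the hyperplane at infinity. We show that every difference descends to a class on $S$ which vanishes on $S\setminus U^+$. Its Chern character is then annihilated by $H$, and Lemma \ref{gram}(b) finishes the proof.

For $b\in B$, take a model for the splitting at $B$ which dominates $S$ and is isomorphic to it over $U^+$. Since $U^+$ is finite over $Y'\times\A^3$, the complement of $U^+$ maps into $\{g_0=0\}$ above a neighborhood of $b$. Apply Lemma \ref{gram}(a) and (K2).

For $a\in A$, take a model $S'\supset U$ which dominates $S$. By (K2), it suffices to show that the differences at $a$ vanish on $(S'\setminus U)\cup\Gamma$. Above $N$ these two closed sets are disjoint, because $\Gamma$ is finite over $X'$. So the restricted complex is a direct sum of two parts. The part on $S'\setminus U$ has a class independent of $j$, by finiteness of the splitting at $A$ and Lemma \ref{gram}(a). By \eqref{small}, the other part is a sum of Koszul complexes, each on three functions with an isolated common zero on a scheme of dimension at most two. After a general linear change, two of the functions already have an isolated zero. The Koszul complex is then the cone of an endomorphism of a perfect complex supported at that point, so its class is zero.
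\end{proof}

\subsection{Normals inside $Y_\infty$}
Proposition \ref{propA} says nothing about surfaces all of whose normals lie in $Y_\infty$. They can have any degree, and it is for them that the absence of lines in $Y$ matters.

\begin{lemma}\label{develop}
Let $X=\{F=0\}$ be an irreducible rational surface with $1<\deg X<p$, whose normals lie on a curve. Then they are dense in an irreducible rational curve $\{\Psi_0=0\}$. Put $v(x)=(\nabla\Psi_0)(\nabla F(x))$. Then $x+kv(x)\subset X$ for every $x\in X$.
\end{lemma}

\begin{proof}
If the normal were constant, two independent directional derivatives of $F$ would vanish and $X$ would be a plane. This gives the first assertion. By Euler's identity $v$ is tangent to $X$, so $\partial=v\cdot\nabla$ is a derivation of the function field of $X$. Differentiating $\Psi_0(\nabla F)=0$ gives $\Hess F(v,v')=0$ for every tangent vector $v'$. Hence $\partial\nabla F$ is parallel to $\nabla F$, and by homogeneity $\partial v$ is parallel to $v$. Rescale $v$ so that one coordinate is $1$. Then $\partial v=0$. The identities $\partial^jF=0$ now say that all derivatives of $\tau\mapsto F(x+\tau v)$ vanish at $0$. As $\deg F<p$, this polynomial is zero.
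\end{proof}

\begin{lemma}\label{frob}
Let $C$ be a smooth projective curve over an algebraically closed field of characteristic $p$. A section of a line bundle on $C\times C^{(p)}$ which has degree less than $p$ in the first variable, and vanishes on the graph of Frobenius, is zero.
\end{lemma}

\begin{proof}
The graph has intersection number $p$ with $C\times\{y\}$.
\end{proof}

Fix an irreducible rational surface $Y$ of bounded degree which contains no rational line. In particular $Y$ is not a plane. Let $Y_\infty^*$ be the union of the dual curves of the non-linear components of $Y_\infty$. Since $p$ is large, none of these dual curves is a line. Let
\begin{equation}\label{B0}
B_0=\{\text{smooth rational points of }Y\text{ whose normal is not in }Y_\infty^*\}.
\end{equation}

\begin{proposition}\label{propB}
Let $X$ be an irreducible rational surface of degree less than $p$, all of whose normals lie in $Y_\infty$. If $A$ is its set of smooth rational points, then $M(A,B_0)\lesssim p^2\deg X$.
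\end{proposition}

\begin{proof}
By Lemma \ref{develop}, $X$ is swept out by an irreducible rational curve $\Theta$ of lines. Either $X$ is a cylinder with a rational direction (possibly a plane), or the directions of the lines trace out a component $\Gamma$ of $Y_\infty^*$. In the second case the tautological family of lines maps birationally onto $X$, with inverse given by $x\mapsto x+kv(x)$. Hence $\Theta$ has Pl\"ucker degree $\deg X$. If moreover $X$ is a cone, then $X_\infty=\Gamma$, and Proposition \ref{propA} applies with the two surfaces exchanged. So in the second case we assume that $X$ is not a cone.

Let $U$ be the cover of $X\times Y$ defined by $W_0$. It is irreducible, since for general $\xi$ the function $x\cdot\eta$ is non-constant of degree less than $p$ on a general plane section of $X$.

\emph{Step 1: the Galois group $\F_p$ acts trivially on $\Hb^6_c(U)$.} By (W1) we may replace $X$ by the tautological family $\mathcal X$ of affine lines $x+kv$ over the normalization of $\Theta$, which is proper over $X$. The non-trivial isotypic parts are then the groups $H^6_c(\mathcal X\times Y,\mathcal L_\psi(W_0))$, where $\mathcal L_\psi$ is the Artin--Schreier sheaf of a non-trivial character. Integration along the lines turns them into
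$$H^4_c(\Sigma,\mathcal L_\psi(x\cdot\eta)),\qquad\Sigma=\{v\cdot\eta=0\}\subset\Theta\times Y.$$
No function $v\cdot\eta$ vanishes identically on $Y$, because $d\eta=-d\xi$ and $Y$ is not a plane. So every component of $\Sigma$ is a surface dominating $\Theta$. We must show that $x\cdot\eta$ is not of the form $w^p-w$ on any component. Suppose that it is.

If $X$ is a cylinder, the component is a product $\Theta\times C$. For general $\xi\in C$ the function $x\cdot\eta(\xi)$ has degree less than $p$ on $\Theta$, so it is constant. Thus $X$ is a plane, and $\xi^p-\xi$ is parallel to its rational normal for all $\xi\in C$. Then the image of $C$ in $\A^3$ is a rational line, contrary to the hypothesis on $Y$.

In the second case, let $K$ be an algebraic closure of $k(\Theta)$, and let $x+Kv$ be the generic line. Write $x=\tilde x^p$ and $v=\tilde v^p$. The vectors $\tilde v$, $v$ and $x-\tilde x$ are independent. Otherwise the lines $x+Kv$ and $\tilde x+K\tilde v$ would meet in $\PP^3$. Lemma \ref{frob}, applied to the Pl\"ucker pairing, would then show that any two lines of $\Theta$ meet, so that $X$ would be a plane, a cylinder or a cone. Let $e_1,e_2,e_3$ be the dual basis.

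By assumption there is an irreducible curve $C\subset Y_K$, of degree at most $p\deg Y$, on which $v\cdot\eta=0$ and $x\cdot\eta=w^p-w$. The functions $\alpha=\tilde v\cdot\xi$ and $\beta=\tilde x\cdot\xi-w$ on $C$ satisfy
$$\alpha^p=v\cdot\xi,\qquad\beta^p-\beta=(x-\tilde x)\cdot\xi.$$
Consequently $\alpha$ and $\beta$ have degree at most $\deg Y$, and
$$\xi=(\alpha e_1-\beta e_3)+(\alpha^pe_2+\beta^pe_3)\quad\text{on }C.$$

If $\alpha$ is constant, then $Y_K$ contains a line with direction $e_3$, so $\tilde v\times v\in Y_\infty$. By Lemma \ref{frob}, $v'\times v''\in Y_\infty$ for all distinct $v',v''\in\Gamma$. This is impossible: since $\Gamma$ is not a line, these products are dense in $\PP^2$.

If $\alpha$ is not constant, the two summands trace out curves $C_1\subset v^\perp$ and $C_2\subset\tilde v^\perp$ whose sum has dimension two. Let $P_Y$ be the equation of $Y$. The first summand has bounded degree and the second factors through Frobenius. So Lemma \ref{frob} shows that $P_Y$ vanishes on all of $C_1+C_2$. The tangents to $C_1$ and $C_2$ are then parallel to $\nabla P_Y\times v$ and $\nabla P_Y\times\tilde v$, and the mixed second derivative gives
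$$\Hess P_Y(\nabla P_Y\times v,\ \nabla P_Y\times\tilde v)=0\quad\text{on }Y_K.$$
At a point of $Y(k)$ this is a bilinear relation between $\tilde v$ and $v$ with coefficients in $k$. By Lemma \ref{frob} it holds on $\Gamma\times\Gamma$, and hence for all pairs of vectors. Thus the second fundamental form of $Y$ vanishes. A general plane section of $Y$ then consists of flexes and has degree less than $p$, so it is a line. This makes $Y$ a plane, and Step 1 is proved.

\emph{Step 2: a model.} We use the splittings \eqref{std}, with $B=B_0$. Let $\bar X,\bar Y$ be the normalized projective closures, with hyperplanes at infinity $H_X=\{x_0=0\}$ and $H_Y=\{\xi_0=0\}$. Above the neighborhood of $B$, the map to $\PP^2$ is given by the sections $x_0,g_1,g_2$ of $\OO(H_X)$. Above that of $A$, it is given by the sections $\xi_0^p,g_1,g_2$ of $\OO(pH_Y)$. Blow up the closures of the two base schemes in $\bar X\times\bar Y$, call the exceptional divisors $E_B$ and $E_A$, and normalize in $U$.

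The divisor $H_X-E_B$ is effective, and above the neighborhood of $B$ it is $\{g_0=0\}$. Regarding $g_0$ as a local equation for it, we see from \eqref{split} that $g_0w$ is regular there. Blow up the closure of the subscheme $\{g_0=g_0w=0\}$, and call the exceptional divisor $E_B'$. Do the same at $A$ with $w-\phi$, obtaining $E_A'$. The result $S\supset U$ is a model for both splittings, and $\F_p$ acts on it. Some combination of
$$H_X,\ H_Y,\ E_A,\ E_B,\ E_A',\ E_B'$$
is ample.

\emph{Step 3: each of these divisors annihilates the differences.} Let $c$ be $\ch_2$ of a difference at $b\in B$; the argument at $a$ is symmetric. The divisors $H_Y,E_A,E_A'$ lie above the boundary of $Y$ and miss the support of $c$. Lemma \ref{gram}(a) shows that $c$ vanishes on $H_X-E_B$ and on $E_B'$.

It remains to show that $H_Xc=0$. Above $b$, the equations $x_0=g_1=g_2=0$ define a single point of $\PP^3$. Choose a general plane, which misses this point, and let $\Delta\subset S$ be its preimage. Lemma \ref{gram}(a) applies to $\Delta\setminus U$. So $c|_\Delta$ comes from $H^4_c(\Delta\cap U)$, and $H_Xc$ comes from $H^6_c(U)$. By Step 1, $H_Xc$ is $\F_p$-invariant in $\Hb^6(S)$. But $\F_p$ permutes the $\alpha_{b,j}$ cyclically, so the translates of $c$ sum to zero. Hence $H_Xc=0$. Lemma \ref{gram}(b) now gives $M(A,B_0)\le p^2\deg X\deg Y$.
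\end{proof}

\section{Proof of Theorem \ref{Main}}\label{sec5}

Assume that $V$ contains no line. We shall prove, without any assumption on $|V|$, that
\begin{equation}\label{goal}
M(A,V)\lesssim p^2|A|^{1/3}\quad\text{for all }A\subset\F_p^3.
\end{equation}
This suffices. Indeed, let $\|f\|_{L^2(V,d\sigma)}=1$ and let $A$ be the set in \eqref{weak}. Then $\lambda^2|A|\le M(A,V)/|V|\lesssim|A|^{1/3}$, which is \eqref{weak}. Since $|(fd\sigma)^\vee|\le1$, the $L^r$ bounds for $r>3$ follow by summing over dyadic $\lambda$.

We treat each irreducible component $Y$ of $\{P=0\}$ over $k$ separately. If $Y$ is not rational, its rational points lie on its intersection with a conjugate, and Lemma \ref{easy}(a) applies. Let $Y$ be rational, and define $B_0$ by \eqref{B0}. The rational points outside $B_0$ lie on a curve of bounded degree. This is clear unless all normals of $Y$ lie in $Y^*_\infty$. In that case Lemma \ref{develop} applies to $Y$, and since $Y$ has no rational line, all its rational points satisfy $v=0$. By Lemma \ref{easy}(a), it remains to bound
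$$M(A):=M(A,B_0).$$
Let $\Psi$ be the form of top degree in the equation of $Y$. Applying Proposition \ref{propA} to each irreducible factor of a polynomial $F\in k[x]$, we see that
\begin{equation}\label{good}
F=0\text{ and }\Psi(\nabla F)\ne0\text{ on }A\quad\Longrightarrow\quad M(A)\lesssim p^2\deg F.
\end{equation}

\subsection{Points on a surface of low degree}

\begin{lemma}\label{smoothpts}
Let $F\in\F_p[x]$ have degree at most $D$, and let $\varepsilon>0$. The rational zeros of $F$ with $\nabla F\ne0$ are covered by a set $A$ with $M(A)\lesssim_\varepsilon p^2D$, a set of $O_\varepsilon(D^3)$ points, and a curve of degree at most $\varepsilon D^2$.
\end{lemma}

\begin{proof}
Since $M(\F_p^3)\le p^3$, we may assume that $D/p$ is so small that all polynomials below have degree less than $p$. Each point in question lies on exactly one component of $\{F=0\}$, which is therefore rational. Proposition \ref{propB} handles the components whose normals all lie in $Y_\infty$. So we may assume that $F$ is square-free and coprime to $G=\Psi(\nabla F)$.

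Let $m(a)$ be the order of vanishing of $G$ on the surface $\{F=0\}$ at a smooth point $a$. Points with $m(a)=0$ are covered by \eqref{good}. The three components of $\nabla F\times\nabla$ are derivations which span the tangent plane at each smooth point and raise degrees by at most $D$. Let $K$ be a large constant depending on $\varepsilon$. The condition $m(a)>K$ is given by equations of degree $O(KD)$. By B\'ezout's theorem, it defines $O_K(D^3)$ isolated points and a curve of degree at most $\deg F\deg G/K\le\varepsilon D^2$.

If $1\le m(a)\le K$, then applying $m(a)-1$ suitable derivations to $G$ gives a polynomial $G'$ such that
$$F(a)=G'(a)=0,\qquad v=\nabla F(a)\times\nabla G'(a)\ne0.$$
There are $O_K(1)$ choices of $G'$, each of degree $O_K(D)$. Fix one. The points at which $\Psi$ does not vanish identically on $v^\perp$ are covered by \eqref{good}, applied to a general linear combination of $F$ and $G'$.

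At the other points $v^\perp$ is a line in $Y_\infty$. So $v$ is parallel to one of boundedly many rational vectors $v_0$, and $\partial_{v_0}F=\partial_{v_0}G'=0$. Apart from $O_K(D^3)$ isolated solutions, these points lie on curve components of $\{F=G'=0\}$ which are everywhere tangent to $v_0$. The derivation $\partial_{v_0}$ preserves the ideal of such a component $C$, so all $\partial_{v_0}^jF$ and $\partial_{v_0}^jG'$ vanish on $C$. By Taylor's formula $F$ and $G'$ vanish on $C+kv_0$, and so $C$ is a line parallel to $v_0$. There are $O_K(D^2)$ such lines, and Lemma \ref{easy}(b) applies.
\end{proof}

\begin{lemma}\label{allpts}
There is a constant $C_0$ with the following property. The rational zeros of a non-zero $F\in\F_p[x]$ of degree at most $D$ are covered by a set $A$ with $M(A)\lesssim p^2D$ and at most $C_0D^3$ further points.
\end{lemma}

\begin{proof}
We may assume that $F$ is square-free and $D<p$. A zero of multiplicity at most $48$ is a non-singular zero of a partial derivative of $F$ of order less than $48$. Apply Lemma \ref{smoothpts} to each of these derivatives. The zeros of higher multiplicity consist of $O(D^3)$ isolated points and a curve. This curve has degree at most $D^2/48$, by B\'ezout's theorem for $F$ and a general first derivative.

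If $\varepsilon$ is small, all the curves obtained have total degree $\delta\le D^2/24$. Vanishing on them imposes at most $\delta(e+1)$ conditions on polynomials of degree at most $e$. So their rational points are zeros of a non-zero polynomial of degree at most $\sqrt{6\delta}\le D/2$, which may be taken rational. Repeat the argument with this polynomial, and sum the geometric series.
\end{proof}

\subsection{Arbitrary sets}
We claim that every non-empty $A\subset\F_p^3$ has a subset $A'$ with
\begin{equation}\label{fraction}
|A'|\gtrsim|A|\quad\text{and}\quad M(A')\lesssim p^2|A|^{1/3}.
\end{equation}
Removing $A'$ and iterating then gives \eqref{goal}, by subadditivity.

Let $D\ge0$ be the largest integer with $C_0D^3\le|A|/2$. Let $A'\subset A$ be maximal among the sets for which there is $F\in k[x]$ of degree at most $D+1$ with $F=0$ and $\Psi(\nabla F)\ne0$ on $A'$. If $4|A'|\ge\binom{D+3}3$, then \eqref{fraction} follows from \eqref{good}.

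Otherwise some non-zero $G\in\F_p[x]$ of degree at most $D$ vanishes on $A'$ together with its gradient. Suppose that $G(a)\ne0$ for some $a\in A$. Adding to $F$ the product of $G$ and a polynomial of degree at most one, we can give $F$ any value and gradient at $a$ without changing them on $A'$. This contradicts maximality. Hence $G$ vanishes on $A$, and Lemma \ref{allpts} gives \eqref{fraction} for a subset containing at least half of $A$. The proof of Theorem \ref{Main} is complete. \qed

\section{Integer points on surfaces}\label{sec6}

We prove Theorem \ref{integer}. Let $\Phi(x)=\sum c_\xi e^{2\pi ix\cdot\xi}$ with $\sum|c_\xi|^2=1$. Take a prime $p$ as in the hypothesis, so large that the frequencies of $\Phi$ are distinct modulo $p$. Let $A$ be the set of $x\in\F_p^3$ with $|\Phi(x/p)|>\lambda$. By \eqref{goal} we have $\lambda^2|A|\lesssim p^2|A|^{1/3}$, that is, $p^{-3}|A|\lesssim\lambda^{-3}$. Hence for $r<3$,
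$$p^{-3}\sum_{x\in\F_p^3}|\Phi(x/p)|^r\lesssim\int_0^\infty\lambda^{r-1}\min(1,\lambda^{-3})\,d\lambda\lesssim1.$$
The left side is a Riemann sum for $\int_{\mathbb T^3}|\Phi|^r$, and we let $p\to\infty$. \qed

\end{document}
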